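\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\upO}{O}
\DeclareMathOperator{\upU}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakk}{\mathfrak{k}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
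\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\HC}{\textup{HC}}
\newcommand{\ev}{\textup{ev}}
\newcommand{\odd}{\textup{odd}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\numberwithin{equation}{section}

\title[Symmetry breaking operators for general linear groups]{Symmetry breaking operators for principal series of real general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

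\begin{abstract}
We determine the space of symmetry breaking operators between arbitrary principal series representations of $\GL(n+1,\RR)$ and $\GL(n,\RR)$, for every $n$ and at all parameters, reducible or not. The poles of certain local $L$-factors define an explicit affine variety $Y$. We prove that the space of symmetry breaking operators is dual to the Chow group of $Y$, and that the higher Ext groups of the Harish-Chandra modules are given by the weight filtration on the cohomology of $Y$. This yields a combinatorial criterion for multiplicity one, and the complete zero set of the holomorphic family of operators defined by Rankin--Selberg integrals. In contrast to rank one, the multiplicities can be exponentially large in $n$, and the zero set has components of codimension greater than two.
\end{abstract}

\maketitle

\section{Introduction}

Many spaces of functions and forms in geometry are reducible principal series representations, and it is at the reducible parameters that intertwining operators are hardest to classify. For operators which intertwine only with respect to a subgroup, complete classifications have been obtained for groups of real rank one. In this paper we solve the problem for a family of pairs of unbounded rank. The answer is geometric: the operators are counted by algebraic cycles on a variety attached to the parameters.

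\subsection{Symmetry breaking operators}
Let $G=\GL(n+1,\RR)$, $n\geq1$, and let $G'=\GL(n,\RR)$ be its upper left block. For smooth admissible representations $\pi$ of $G$ and $\tau$ of $G'$, the elements of $\Hom_{G'}(\pi|_{G'},\tau)$ are called \emph{symmetry breaking operators}. By Sun--Zhu~\cite{SZ12} this space has dimension at most one if $\pi$ and $\tau$ are irreducible. Kobayashi's program~\cite{Kob15} asks for its description, in particular for all principal series.

The model for an answer comes from rank one. Kobayashi--Speh~\cite{KS15} treated the spherical principal series of $(\upO(1,n),\upO(1,n-1))$. Frahm--{\O}rsted~\cite{FO} reproved their results with Harish-Chandra modules and extended them to $(\upU(1,n),\upU(1,n-1))$. In both cases there is a holomorphic family of operators whose zero set is discrete. The multiplicity is two on this set and one elsewhere. Further classifications in rank one can be found in \cite{KS18,FW20}.

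In higher rank, parts of this picture are known. Generic multiplicities were studied by Frahm~\cite{Fra23}. For our pair, Ditlevsen--Frahm~\cite{DF} constructed a holomorphic family, related it to Rankin--Selberg integrals and found a part of its zero set. Ditlevsen--Labriet~\cite{DL} classified the differential operators for generic parameters, and for all parameters if $n=2$. Kobayashi--Speh~\cite{KS25} studied the stability of multiplicities under translation. The higher Ext groups, introduced into branching problems by Prasad~\cite{Pra18}, are finite-dimensional by Li~\cite{Li}. In the smooth category Wu--Zhang~\cite{WZ} computed their Euler characteristic and proved their vanishing for irreducible generic representations. We know of no earlier determination of all multiplicities between principal series in arbitrary rank.

\subsection{Symmetry breaking of principal series}
For a character $\omega=|\cdot|^{d\omega}\sgn^\epsilon$ of $\RR^\times$, with \emph{exponent} $d\omega\in\CC$ and $\epsilon\in\{0,1\}$, let $L(s,\omega)=\Gamma_\RR(s+d\omega+\epsilon)$, where $\Gamma_\RR(s)=\pi^{-s/2}\Gamma(s/2)$. Writing $\iota(x)=x$, we have
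\begin{equation}\label{eq:pole}
 L(s,\omega)=\infty\quad\Longleftrightarrow\quad\omega|\cdot|^s\in\iota^{-\NN}.
\end{equation}
Let $\chi=(\chi_1,\ldots,\chi_{n+1})$ and $\eta=(\eta_1,\ldots,\eta_n)$ be tuples of arbitrary characters. Let $\pi_\chi$ and $\tau_\eta$ be the representations of $G$ and $G'$ obtained by normalized smooth induction from the upper triangular Borel subgroups. Put
$$ \sP=\{(i,j):L(\tfrac12,\chi_i\eta_j)=\infty\},\qquad \sQ=\{(i,j):L(\tfrac12,\chi_i^{-1}\eta_j^{-1})=\infty\}. $$
For indices of $\chi$ write $i\to k$ if $i<k$ and $L(1,\chi_i\chi_k^{-1})=\infty$. Define $j\to l$ for indices of $\eta$ in the same way.

Let $\AA$ be the vector space of triples $(t,t',v)$ of complex matrices of sizes $(n+1)\times(n+1)$, $n\times n$ and $(n+1)\times n$ such that
$$ t_{ki}=0\ \text{ unless }i\to k,\qquad t'_{jl}=0\ \text{ unless }j\to l,\qquad v_{ij}=0\ \text{ unless }(i,j)\in\sP. $$
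As $t$ and $t'$ are nilpotent, we can define
\begin{equation}\label{eq:Y}
 Y=\Big\{(t,t',v)\in\AA:\Big(\sum_{d\geq0}(-1)^d\,t^d(tv+vt')\,t'^d\Big)_{kl}=0\text{ for all }(k,l)\in\sQ\Big\}.
\end{equation}

\begin{thmalph}[see Theorem~\ref{thm:homology} and Proposition~\ref{prop:continuity}]\label{thm:A}
For all $n$, $\chi$ and $\eta$ we have
$$ \Hom_{G'}(\pi_\chi|_{G'},\tau_{\eta^{-1}})=\Hom_{(\frakg',K')}\big((\pi_\chi)_\HC,(\tau_{\eta^{-1}})_\HC\big)\cong\CH_*(Y)^*, $$
where $\CH_*(Y)$ is the total Chow group of $Y$. More generally, for all $i\geq0$,
$$ \Ext^i_{(\frakg',K')}\big((\pi_\chi)_\HC,(\tau_{\eta^{-1}})_\HC\big)\cong\bigoplus_k\gr^W_{2k}H_c^{2k+i}(Y), $$
where $W$ is Deligne's weight filtration.
\end{thmalph}

In particular, these spaces depend only on the finite pattern of poles, and the multiplicity is at least the number of irreducible components of $Y$.

\subsection{The holomorphic family}
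The Rankin--Selberg integral, divided by $\prod_{i,j}L(\frac12,\chi_i\eta_j)$, is a $G'$-invariant bilinear form $Z^\circ$ on $\pi_\chi\times\tau_\eta$ which depends holomorphically on all exponents. We view it as a family of symmetry breaking operators. A \emph{zigzag} is a pair of chains
$$ i_0\to\cdots\to i_p,\quad j_0\to\cdots\to j_q\qquad\text{with}\qquad|p-q|=1,\quad(i_0,j_0)\in\sP,\quad(i_p,j_q)\in\sQ. $$

\begin{thmalph}[see Corollary~\ref{cor:one}]\label{thm:B}
The following are equivalent:
\begin{enumerate}
\item $\dim\Hom_{G'}(\pi_\chi|_{G'},\tau_{\eta^{-1}})=1$;
\item $Z^\circ\neq0$ at $(\chi,\eta)$;
\item the groups $\Ext^i$ in Theorem~\ref{thm:A} vanish for all $i>0$;
\item there is no zigzag.
\end{enumerate}
If they fail, the multiplicity is at least two.
\end{thmalph}

Thus the zero set of $Z^\circ$ is an explicit locally finite union of affine subspaces, of even codimensions $p+q+1$. We can also describe how $Z^\circ$ vanishes. Deform the characters to $\chi_i|\cdot|^{y_i}$ and $\eta_j|\cdot|^{z_j}$. Let $S=\CC[y,z]$, and let $\calO$ be the ring of germs of holomorphic functions of $(y,z)$ at $0$, with maximal ideal $\frakm$. The diagonal torus $T$ of $\GL(n+1,\CC)\times\GL(n,\CC)$ acts on $\AA$ and on $Y$; the entries $t_{ki}$, $t'_{jl}$, $v_{ij}$ have weights $y_k-y_i$, $z_l-z_j$, $y_i+z_j$. Every $T$-stable subvariety of $\AA$ has a class in $\CH^T_*(\AA)=S$, its multidegree.

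\begin{thmalph}[see Theorem~\ref{thm:ideal}]\label{thm:C}
The ideal $\calJ\subseteq\calO$ generated by the values of $Z^\circ$ on $K\times K'$-finite vectors is generated by the multidegrees of the $T$-stable subvarieties of $Y$. Each linear form on $\calJ/\frakm\calJ$ defines a symmetry breaking operator which is a derivative of $Z^\circ$. All operators arise in this way if and only if the resulting surjection $\CH_*(Y)\to\calJ/\frakm\calJ$ is injective.
\end{thmalph}

\subsection{Examples}
If $Y$ is the union of the coordinate hyperplanes in $\CC^d$, then its complement is a torus, and Theorem~\ref{thm:A} gives $\dim\Ext^i=\binom{d}{i+1}$.

(1) For $n=1$ we have $Y=\AA$ unless $(1,1)\in\sP$ and $(2,1)\in\sQ$. In that case $Y=\{t_{21}v_{11}=0\}$ and the multiplicity is two. This is the behaviour found in \cite{KS15,FO}.

(2) Let $n=2$, $\chi=(|\cdot|^{-1},1,|\cdot|)$ and $\eta=(|\cdot|^{-1/2}\sgn,|\cdot|^{1/2}\sgn)$. Then $\pi_\chi$ is the space of functions on the flag manifold of $\RR^3$, and $\tau_{\eta^{-1}}$ is the space of one-forms on $\PP^1(\RR)$. We find $\sP=\{(1,1)\}$, $\sQ=\{(3,2)\}$ and
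$$ Y=\{t_{32}t_{21}v_{11}t'_{12}=0\}\subseteq\CC^4. $$
The groups $\Ext^0,\ldots,\Ext^3$ have dimensions $4,6,4,1$, and the four operators are first derivatives of $Z^\circ$. Near this point the zero set of $Z^\circ$ has codimension four.

(3) Put $r=\lfloor\frac{n+1}2\rfloor$. Choose $(\chi_{2j-1},\chi_{2j},\eta_j)$ as in (1) for $j\leq r$, with otherwise generic exponents. Then $Y$ is a union of $2^r$ linear spaces of the same dimension, and the multiplicity is $2^r$.

\subsection{Method}
The approach of \cite{FO} encodes an operator by scalars and solves the relations between them. We follow this idea, but index the scalars by the constituents of a tensor product with a finite-dimensional representation instead of by $K$-types. Every principal series is resolved by summands of such tensor products. For these summands the scalars are Rankin--Selberg integrals, and the relations between them are already visible in codimension one. The same relations describe the equivariant homology of a variety, which gives the link with $Y$.

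Several ideas are borrowed. The resolutions are modelled on Soergel bimodules~\cite{Soe92} and Rouquier complexes~\cite{Rou06}, and the reduction to codimension one on Chang--Skjelbred~\cite{CS74}. Whittaker functionals on tensor products go back to Kostant~\cite{Kos78}, and tensor products were used for Rankin--Selberg integrals in \cite{Jac09}. The passage from such complexes to weight filtrations is familiar from link homology~\cite{STZ17}. The general shape of $Y$ was suggested by relative Langlands duality~\cite{BZSV}, none of whose conjectures is used.

We point out what is not proved. We have no closed combinatorial formula for $\dim\CH_*(Y)$, and we do not decide whether the map in Theorem~\ref{thm:C} is always injective. The higher Ext groups are computed only for Harish-Chandra modules. Orthogonal and unitary groups of higher rank are not treated.

\subsection{Structure of the paper}
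Section~\ref{sec:prelim} fixes notation and recalls the facts we need about Rankin--Selberg integrals. In Section~\ref{sec:scalar} we compute the coinvariants of tensor products, and in Section~\ref{sec:geometry} we identify them with homology groups. Section~\ref{sec:main} contains the resolution of a principal series and the proofs of the main theorems. Appendix~\ref{app} collects standard properties of equivariant homology.

\medskip
\paragraph{\bf Notation.} $\NN=\{0,1,2,\ldots\}$, $K=\upO(n+1)$, $K'=\upO(n)$. Lie algebras are complexified. Chow groups and (co)homology groups have complex coefficients.

\section{Preliminaries}\label{sec:prelim}

\subsection{Families of principal series}
Put $\bG=G\times G'$ and $\bK=K\times K'$, and embed $G'$ diagonally into $\bG$. We call $\xi=(\chi,\eta)$ a \emph{parameter} and write $I(\xi)$ for the Harish-Chandra module of $\pi_\chi\widehat\otimes\tau_\eta$, realized on $\bK$. Since $\tau_{\eta^{-1}}$ is contragredient to $\tau_\eta$,
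\begin{equation}\label{eq:ExtHom}
 \Ext^i_{(\frakg',K')}\big((\pi_\chi)_\HC,(\tau_{\eta^{-1}})_\HC\big)\cong H_i(\frakg',K';I(\xi))^*.
\end{equation}
We abbreviate the functor of coinvariants by $\Phi=H_0(\frakg',K';\cdot)$.

Let $\xi(y,z)=(\chi_i|\cdot|^{y_i},\eta_j|\cdot|^{z_j})_{i,j}$. We write $\calI(\xi)$ for $I(\xi)\otimes\calO$ with the action belonging to $\xi(y,z)$, and $\calK$ for the fraction field of $\calO$. The \emph{critical hyperplanes} are those on which two exponents of $\chi$, or two exponents of $\eta$, differ by an integer after the deformation. Outside them $I(\xi(y,z))$ is irreducible, so the endomorphisms of $\calI(\xi)$ are the scalars in $\calO$. The critical hyperplanes through $0$ define the \emph{critical primes} of $\calO$. None of this changes if the characters are multiplied by powers of $\iota$.

\subsection{Tensor products}\label{sec:tensor}
A \emph{step} consists of a sign and one of the two factors $\GL(m,\RR)$ of $\bG$. Let $V^+=\CC^m$ be the standard representation of this factor and $V^-$ its dual. For every $(\frakg\oplus\frakg',\bK)$-module $M$,
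$$ X=\pm\Big(\sum_{b,c}E_{bc}\otimes E_{cb}+\frac{m-1}2\Big) $$
is an endomorphism of $M\otimes V^\pm$, natural in $M$.

By the tensor identity, $\calI(\xi)\otimes V^\pm$ has a filtration with $m$ subquotients $\calI(\xi')$. For the $i$-th one, $\xi'$ arises from $\xi$ by multiplying the $i$-th character of the chosen factor by $\iota^{\pm1}$. In the case of $V^+$, the $i$-th subquotient lies below the $k$-th if $i<k$. Expressing $X$ through Casimir operators, one sees that it acts on the $i$-th subquotient by $\lambda_i$, the exponent of the $i$-th character of $\xi(y,z)$.

Now fix a sequence of steps, with representations $V_1,\ldots,V_k$ of dimensions $m_1,\ldots,m_k$, and put $F=V_1\otimes\cdots\otimes V_k$. We obtain commuting endomorphisms $X_1,\ldots,X_k$ of $\calI(\xi)\otimes F$. A \emph{path} $p$ is a choice of an index at each step. It leads from $\xi$ to a parameter $\xi_p$ and determines eigenvalues $X_r(p)\in S$. Outside the critical hyperplanes these eigenvalues separate the paths, and $I(\xi(y,z))\otimes F$ is the direct sum of the joint eigenspaces $I(\xi_p(y,z))$.

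Let $R$ be the $S$-algebra generated by the $X_r$, regarded as an algebra of functions on the set of paths. The $r$-th step multiplies the polynomial $\Pi(u)=\prod_i(u-\lambda_i)$ of its factor by $(u-X_r\mp1)/(u-X_r)$. Hence at every stage the coefficients of $\Pi$ are polynomials over $S$ in the preceding $X_r$, and the next $X_r$ acting on this factor is a root of $\Pi$. So the monomials of degree less than $m_r$ in each $X_r$ span $R$. Their number is the number of paths, so they form a basis.

A \emph{letter} $(\pm,a)$ is a step together with a number $a\in\CC$. If $M$ has a finite filtration by modules $\calI(\xi)$, then $M\otimes V^\pm$ splits according to the eigenvalues of $X$ at $(y,z)=0$. We write $\Theta^\pm_aM$ for the summand with eigenvalue $a$; this is an exact functor. A \emph{word} $\ba$ is a sequence of letters $(\pm,a_r)$. Applying the corresponding functors to $\calI(\xi)$, in the order of the letters, gives a direct summand $\calP_\ba$ of $\calI(\xi)\otimes F$. A path \emph{follows} $\ba$ if $X_r(p)$ has constant term $a_r$ for all $r$. The restriction of $R\otimes_S\calO$ to these paths is a direct factor $R_\ba$ of $R\otimes_S\calO$, which is a local ring if it is non-zero.

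\subsection{Rankin--Selberg integrals}\label{sec:RS}
Let $N\subseteq G$ and $N'\subseteq G'$ be the groups of upper triangular unipotent matrices. Fix a generic unitary character $\psi$ of $N\times N'$ which is trivial on the diagonal copy of $N'$. A \emph{Whittaker functional} is a continuous $\psi$-equivariant functional on a Casselman--Wallach representation of $\bG$. For such a functional $\mu$ put
$$ Z_\mu(f)=\int_{N'\backslash G'}\mu(hf)\,dh. $$
Let $L(\xi)=\prod_{i,j}L(\frac12,\chi_i\eta_j)$. We use the following results; see \cite[Theorem~15.4.1]{Wal92} for the first and Jacquet~\cite{Jac09} for the others.
\begin{enumerate}
\item[(W1)] The Whittaker functionals of a principal series form a line. It is spanned by Jacquet's functional $\mu_\xi$, which is entire in the exponents.
\item[(W2)] The integral $Z_{\mu_\xi}$ converges absolutely if $\eta$ is twisted by $|\cdot|^s$ with $\operatorname{Re}s$ large, locally uniformly in the exponents. The estimates for Whittaker functions which prove this also allow a matrix coefficient of a finite-dimensional representation as an extra factor.
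\item[(W3)] The quotient $Z^\circ_\xi=Z_{\mu_\xi}/L(\xi)$ extends to an entire family of continuous $G'$-invariant functionals.
\item[(W4)] For a non-zero Whittaker functional $\mu$ on an irreducible representation $\pi\widehat\otimes\tau$, the continuation of $Z_\mu/L(\frac12,\pi\times\tau)$ in the twist $s$ is non-zero for every $s$.
\end{enumerate}

\begin{lemma}\label{lem:nonzero}
If $\mu\neq0$ and $Z_\mu$ lies in the interior of its half-plane of convergence, then $Z_\mu\neq0$.
\end{lemma}

\begin{proof}
Choose a minimal closed subrepresentation on which $\mu$ is non-zero. Then $\mu$ descends to an irreducible quotient of it, and we apply (W4), using that $1/L$ is entire.
\end{proof}

Let $\phi^\pm$ be the functional on $V^\pm$ which is invariant under upper triangular unipotent matrices. So $\phi^+$ is the coefficient of $e_m$, and $\phi^-$ is the coefficient of $e_1^*$.

\begin{lemma}\label{lem:triangular}
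Let $\mu$ be a Whittaker functional on $M$ and $0\leq d<m$.
\begin{enumerate}
\item $(\mu\otimes\phi^+)\circ X^d$ vanishes on $M\otimes e_b$ for $b<m-d$, and equals $c\mu$ on $M\otimes e_{m-d}$.
\item $(\mu\otimes\phi^-)\circ X^d$ vanishes on $M\otimes e_b^*$ for $b>d+1$, and equals $c\mu$ on $M\otimes e^*_{d+1}$.
\end{enumerate}
Here $c$ denotes non-zero constants which do not depend on $M$ or $\mu$.
\end{lemma}

\begin{proof}
Let $\nu$ be a Whittaker functional on $M\otimes V^+$ whose components $\nu_b=\nu(\cdot\otimes e_b)$ vanish for $b<r$. For $j<r\leq b$ equivariance gives $\nu_b\circ E_{jb}=d\psi(E_{jb})\nu_b$. Hence, for $j<r$,
$$ (\nu\circ X)_j=\sum_{b\geq r}\nu_b\circ E_{jb}=\delta_{j,r-1}\,d\psi(E_{r-1,r})\,\nu_r. $$
This proves (1) by induction, and (2) is proved in the same way.
\end{proof}

Let $\mu_F$ be the tensor product of $\mu_{\xi(y,z)}$ with the functionals $\phi^\pm$ of the steps. By Lemma~\ref{lem:triangular} and induction on the number of steps,
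\begin{equation}\label{eq:injective}
 r\mapsto\mu_F\circ r\quad\text{is injective on the fibre of $R$ at every point $(y,z)$.}
\end{equation}

\section{Coinvariants and scalar relations}\label{sec:scalar}

In this section words are applied to a parameter $\xi^0$ which is \emph{spherical and dominant}. This means that all characters are trivial on $-1$, and that the real parts of the exponents decrease strictly in both factors. Let $\mathfrak D$ be the convex open set of all $(y,z)$ for which $\xi^0(y,z)$ is again dominant.

\subsection{Reflexivity}
Let $P=P_G\otimes P_{G'}$, where $P_G=\mathcal U(\frakg)\otimes_{\mathcal U(\frakk)}\CC$ and $P_{G'}$ is defined likewise. Its endomorphism ring $D$ consists of the polynomials in the exponents which are symmetric in both factors, and $\calO$ is flat over $D$. For $(y,z)\in\mathfrak D$ the spherical vector generates $I(\xi^0(y,z))$, see \cite{Kos69}. By \cite{KR71}, each $\bK$-isotypic component of $P$ is free over $D$, and its rank is the dimension of the corresponding component of the principal series. Therefore
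\begin{equation}\label{eq:P}
 \calI(\xi^0)\cong P\otimes_D\calO.
\end{equation}

\begin{proposition}\label{prop:reflexive}
Let $F$ be a finite-dimensional representation of $\bG$. Then $H_i(\frakg',K';P\otimes F)=0$ for $i>0$, and $\Phi(P\otimes F)$ is a finitely generated reflexive $D$-module of rank $\dim F$.
\end{proposition}

\begin{proof}
As a $(\frakg',K')$-module, $P\otimes F\cong\mathcal U(\frakg')\otimes_{\mathcal U(\frakk')}(P_G\otimes F)$. So it is projective, and $\Phi(P\otimes F)\cong(P_G\otimes F)^{K'}$. For the filtration by degree on $P_G$ we obtain
$$ \gr\Phi(P\otimes F)=(\CC[\Sym]\otimes F)^{K'}, $$
where $\Sym$ is the space of complex symmetric matrices of size $n+1$. Write such a matrix as $\left(\begin{smallmatrix}x&b\\b^t&c\end{smallmatrix}\right)$. The ring $\gr D$ acts through the coefficients of the characteristic polynomials of this matrix and of $x$. These generate the same ring as $c$, $\operatorname{tr}x^{d+1}$ and $b^tx^db$ for $0\leq d<n$, so $\gr D=\CC[\Sym]^{K'}$ by the first fundamental theorem. Hence the module is finitely generated. Diagonalizing $x$ shows that the generic fibre of the quotient map is a free orbit of $\upO(n,\CC)$, so the rank is $\dim F$.

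We claim that coprime elements $f_1,f_2\in\gr D$ stay coprime in $\CC[\Sym]$. A common irreducible factor $f$ would transform under a character of $\SO(n)$. A reflection $g\in K'$ inverts this character, so $f\cdot gf$ would be a non-constant invariant dividing $f_1^2$ and $f_2^2$. This proves the claim. Thus $f_1,f_2$ is a regular sequence on $\CC[\Sym]\otimes F$ and on its direct summand $\gr\Phi(P\otimes F)$. The latter is torsion-free, hence reflexive.

A finitely generated module $M$ over a polynomial ring is reflexive if and only if the support of $\Ext^i(M,D)$ has codimension at least $i+2$ for all $i\geq1$. Since $\gr\Ext^i(M,D)$ is a subquotient of $\Ext^i(\gr M,\gr D)$, reflexivity passes from $\gr M$ to $M$.
\end{proof}

\subsection{The relations}
Fix a sequence of steps. The idempotent $1_p$ of a path $p$ is a polynomial in the $X_r$ whose coefficients are rational functions, regular outside the critical hyperplanes. It yields a rational family of continuous projections $\pr_p$ onto the principal series with parameter $\xi^0_p(y,z)$. By (W1) and \eqref{eq:injective},
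$$ \mu_F\circ1_p=c_p\cdot\mu_{\xi^0_p(y,z)}\circ\pr_p, $$
where $c_p$ is meromorphic and has neither zeros nor poles outside the critical hyperplanes. By (W3), the integral $\zeta_p=Z_{\mu_F\circ1_p}$ continues to a meromorphic family of continuous $G'$-invariant functionals. We write $\zeta=(\zeta_p)_p$.

\begin{theorem}\label{thm:relations}
For every word $\ba$, the map $\zeta$ identifies $\Phi(\calP_\ba)$ with the module $\Gamma_\ba$ of all tuples $(f_p)$ in $\calK$, indexed by the paths following $\ba$, which satisfy the following condition at each prime $\frakq\subseteq\calO$ of height one:
\begin{align}
 f_p&\in L(\xi^0_p(y,z))\,\calO_\frakq\quad\text{for all }p &&\text{if $\frakq$ is not critical,}\label{eq:rel1}\\
 \textstyle\sum_pr(p)f_p&\in\calO_\frakq\quad\text{for all }r\in R_\ba &&\text{if $\frakq$ is critical.}\label{eq:rel2}
\end{align}
\end{theorem}

\begin{proof}
We prove the corresponding statement for $\calI(\xi^0)\otimes F$ and all paths; the theorem then follows by applying the idempotent of $\ba$. Let $\mathcal G$ be the sheaf of modules on $\mathfrak D$ generated by the values of $\zeta$ on $\bK$-finite vectors. It is generated by the image of $\Phi(P\otimes F)$, so it is coherent by Proposition~\ref{prop:reflexive}.

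Outside the critical hyperplanes the tensor product is a direct sum of irreducible principal series. By (W3) and (W4), $\mathcal G$ is there freely generated by the functions $L(\xi^0_p(y,z))$, one for each path. This determines the localizations of the stalk $\mathcal G_0$ at the non-critical primes, as in \eqref{eq:rel1}.

Let $R^\vee$ be the sheaf of tuples for which $\sum_pr(p)f_p$ is holomorphic for all $r\in R$. It is the locally free sheaf dual to $R$. By (W2) there is an open set $\Omega\subseteq\mathfrak D$ on which all integrals
$$ Z_{\mu_F\circ r}=\textstyle\sum_pr(p)\zeta_p\qquad(r\in R) $$
converge and are holomorphic, and which is reached from any point of $\mathfrak D$ by a sufficiently large twist. On $\Omega$ we have $\mathcal G\subseteq R^\vee$. If equality failed at some point, then by Nakayama's lemma there would be a non-zero $r$ in the fibre of $R$ with $Z_{\mu_F\circ r}=0$. This contradicts \eqref{eq:injective} and Lemma~\ref{lem:nonzero}.

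The critical hyperplanes are stable under twisting, so each one through $0$ meets $\Omega$. Its intersection with $\mathfrak D$ is connected, and the locus where the coherent sheaves $\mathcal G$ and $R^\vee$ differ is analytic. Hence they agree after localization at each critical prime, which gives \eqref{eq:rel2}.

Finally, by \eqref{eq:P} and Proposition~\ref{prop:reflexive}, $\Phi(\calI(\xi^0)\otimes F)$ is reflexive of rank $\dim F$. It surjects onto $\mathcal G_0$, which has the same rank, so the two are isomorphic. A reflexive module is the intersection of its localizations at the primes of height one.
\end{proof}

\subsection{Wall crossing}
Suppose that at some stage $a$ and $a+1$ each occur exactly once among the exponents of one factor. The \emph{crossing} $\theta$ is the pair of letters $(-,a+1),(+,a)$ for this factor. The coevaluation $M\to M\otimes V^-\otimes V^+$ induces a natural map $\kappa:M\to\theta M=\Theta^+_a\Theta^-_{a+1}M$.

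\begin{lemma}\label{lem:crossing}
\begin{enumerate}
\item Suppose that $a+1$ and $a$ are the exponents of $\xi$ at the indices $i$ and $k$, where $i<k$. Let $\xi'$ arise by multiplying these two characters by $\iota^{-1}$ and $\iota$. Then there is an exact sequence
$$ 0\to\calI(\xi)\xrightarrow{\ \kappa\ }\theta\calI(\xi)\to\calI(\xi')\to0. $$
\item Let $\ba'$ arise from $\ba$ by deleting a crossing. Identify the paths following $\ba'$ with those paths following $\ba$ which lower and raise the same index at this crossing. Then $\kappa:\Phi(\calP_{\ba'})\to\Phi(\calP_\ba)$ is injective, and its image is $\Gamma_{\ba'}$ extended by zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a principal series at a generic point, with exponents $\lambda_1,\ldots,\lambda_m$ in the chosen factor and with Whittaker functional $\mu$. Comparing infinitesimal characters, the coevaluation has non-zero components only on the paths $(i,i)$. By (W1), the component on $(i,i)$ pulls $\mu\otimes\phi^-\otimes\phi^+$ back to $c_i\mu$ for some scalar $c_i$. Now insert $X^d$ for the first step. Since $\phi^+$ picks out the term $e_m^*\otimes e_m$ of the coevaluation, Lemma~\ref{lem:triangular}~(2) gives $\sum_ic_i\lambda_i^d=c\,\delta_{d,m-1}$ for $0\leq d<m$. Therefore
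\begin{equation}\label{eq:ci}
 c_i=c/\Pi'(\lambda_i),\qquad c\neq0.
\end{equation}
If $i$ is the index with exponent $a+1$, then $c_i$ is a unit of $\calO$.

(1) By Section~\ref{sec:tensor}, $\theta\calI(\xi)$ has the submodule $\calI(\xi)$ with quotient $\calI(\xi')$. The composition of $\kappa$ with the quotient map vanishes generically and hence vanishes. So $\kappa$ is multiplication by an element of $\calO$. Since $c_i$ is a unit, $\kappa$ is non-zero at the origin, and this element is a unit.

(2) The later steps are natural in $M$. So $\zeta\circ\kappa$ is the extension by zero of $\zeta$ multiplied by the function \eqref{eq:ci}, evaluated along each path at the stage of the crossing. The coefficients of $\Pi$ lie in the henselian local ring $R_{\ba'}$, and $a+1$ is a simple root of its reduction. Hence the root $\lambda_i$ lies in $R_{\ba'}$, and $\Pi'(\lambda_i)$ is a unit of this ring. Multiplication by such a unit preserves $\Gamma_{\ba'}$.
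\end{proof}

\section{The geometry of the relations}\label{sec:geometry}

\subsection{Chains of filtrations}
We allow in this section any parameter $\xi=(\chi,\eta)$ consisting of $\alpha$ characters $\chi_i$ and $\beta$ characters $\eta_j$, where $\alpha,\beta\geq0$. Let $A=\CC^\alpha$ and $B=\CC^\beta$, with bases $e_i$ and $f_j$ on which the diagonal torus $T$ has weights $y_i$ and $z_j$.

For $a\in\CC$ let $A^{[a]}$ be the span of the $e_i$ with $d\chi_i\in a+\ZZ$. A \emph{filtration} of $A$ is a family of subspaces $A_a\subseteq A^{[a]}$, $a\in\CC$, with $A_{a-1}\subseteq A_a$, which increases from $0$ to $A^{[a]}$ along each coset of $\ZZ$. In the \emph{coordinate filtration} $A^\chi_\bullet$, the space $A_a$ is spanned by the $e_i$ with $d\chi_i\in a-\NN$. The same definitions apply to $B$.

A letter $(-,a)$ of the first factor modifies a filtration by adding to $A_{a-1}$ a line in $A_a/A_{a-1}$. A letter $(+,a)$ replaces $A_a$ by a hyperplane containing $A_{a-1}$. Letters of the second factor modify the filtration of $B$. For a word $\ba$, let $C_\ba$ be the variety of all sequences of such modifications starting from $(A^\chi_\bullet,B^\eta_\bullet)$.

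The variety $C_\ba$ is a tower of projective bundles. Its $T$-fixed points are the paths $p$ following $\ba$, and the path $p$ ends at the coordinate filtrations of $\xi_p$. The line added or removed by the $r$-th letter has weight $X_r(p)-a_r$ at $p$. The Chern classes of these lines generate $H_T^*(C_\ba)$, so restriction to the fixed points gives
\begin{equation}\label{eq:R}
 H^*_T(C_\ba)\otimes_S\calO=R_\ba.
\end{equation}

Let $\sE^\ev$ and $\sE^\odd$ be the subspaces of $A\otimes B$ spanned by the $e_i\otimes f_j$ for which $\chi_i\eta_j|\cdot|^{1/2}$ lies in $\iota^\ZZ$ and in $\iota^\ZZ\sgn$, respectively. For a pair of filtrations put $\sE(A_\bullet,B_\bullet)=\sum_{a+b=-1/2}A_a\otimes B_b$. We define
$$ \oY_\ba=\{(c,v)\in C_\ba\times\sE^\ev:v\in\sE(A_\bullet,B_\bullet)\}, $$
where $(A_\bullet,B_\bullet)$ is the last pair in the sequence $c$. By \eqref{eq:pole}, the fibre $\sE_p$ of $\oY_\ba$ over a path $p$ is spanned by the $e_i\otimes f_j$ for which the $(i,j)$-th factor of $L(\xi_p)$ has a pole. These poles are simple, so
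\begin{equation}\label{eq:Euler}
 L(\xi_p(y,z))\,\calO=\Big(\prod\text{weights of }\sE_p\Big)^{-1}\calO.
\end{equation}

\subsection{Reflexivity}
We refer to Appendix~\ref{app} for the equivariant Borel--Moore homology $H^T_*$ and the notion of an even variety. We write $\pd$ for projective dimension over $S$.

\begin{lemma}\label{lem:strata}
The variety $\oY_\ba$ is even, and $\pd H^T_*(\oY_\ba)\leq\min(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Grade $A$ and $B$ by the classes of the characters modulo $\iota^\ZZ$. Then $\sE^\ev$ is a direct sum of matrix spaces, and it is stable under the graded automorphisms. Choose a Borel subgroup of this automorphism group which contains $T$ and fixes the initial filtrations. By Gaussian elimination it has finitely many orbits on $\sE^\ev$, represented by partial permutation matrices. An orbit $O$ of rank $r\leq\min(\alpha,\beta)$ is an equivariant bundle of affine spaces over the $T$-orbit of its representative. So $O$ is even, and $H^T_*(O)$ is the quotient of $S$ by $r$ independent linear forms.

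For $v\in\sE^\ev$, a pair of filtrations, and $a+b\in\frac12+\ZZ$, let $\rho(a,b)$ be the rank of the image of $v$ in $(A^{[a]}/A_a)\otimes(B^{[b]}/B_b)$. Stratify $C_\ba\times\sE^\ev$ by the orbit of $v$ and by the functions $\rho$ of all pairs in the sequence. We have $v\in\sE(A_\bullet,B_\bullet)$ if and only if $\rho(a,b)=0$ whenever $a+b=-\frac32$. Hence $\oY_\ba$ is a union of strata.

The initial function $\rho$ is constant on $O$. Consider a letter $(\pm,a)$ of the first factor. The subspaces
$$ W_b=\big((v(B_b^\perp)+A_{a-1})\cap A_a\big)/A_{a-1} $$
form a chain in $A_a/A_{a-1}$, and $\dim W_b=\rho(a-1,b)-\rho(a,b)$. Given the old function $\rho$, the new one records precisely which $W_b$ contain the chosen line, or which are contained in the chosen hyperplane. Thus the choices leading to a prescribed function form the complement of one projective subspace in another. The same holds for the second factor. So each stratum is a tower of bundles of such complements over an orbit $O$, and its homology is a direct sum of shifts of $H^T_*(O)$. The lemma follows from \ref{app:even}.
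\end{proof}

\begin{lemma}\label{lem:small}
We have $\pd H^T_*(\oY_\ba)\leq\max(0,\alpha+\beta-3)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:strata} we may assume that $\alpha,\beta\in\{1,2\}$. A letter then either leaves no choice, or chooses an arbitrary line in a two-dimensional $A$ or $B$. So $C_\ba$ is a product of projective lines. The last filtrations depend on at most one line $\ell\subseteq A$ and at most one line $\ell'\subseteq B$. The other factors split off from $\oY_\ba$ and do not change the projective dimension.

We are left with a variety $Y_0\subseteq(\PP^1)^d\times\sE^\ev$, where $d\leq\alpha+\beta-2$. It is a vector bundle over each $T$-orbit in $(\PP^1)^d$, and an orbit of dimension $e$ contributes a module of projective dimension $e$. Hence $\pd H^T_*(Y_0)\leq d$, and only the case $d=\alpha+\beta-2\geq1$ remains.

In this case it suffices to find an orbit of codimension one over which the fibres have the generic dimension. Its union with the open orbit is $\CC\times(\CC^\times)^{d-1}$, and using this union as a stratum improves the bound to $d-1$.

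If $d=1$, say $(\alpha,\beta)=(2,1)$, the fibre dimension can jump only if $\sE^\ev$ is a line, and then only at one point. Let $d=2$. If $\sE^\ev$ is stable under $\GL(A)$ or $\GL(B)$, the fibre dimension is independent of one of the two lines. Otherwise, after renumbering, $\sE^\ev$ is spanned by $e_1\otimes f_1$ and $e_2\otimes f_2$. The space $\sE(A_\bullet,B_\bullet)$ is then independent of one of the lines, or it equals $\ell\otimes\ell'$ or $\ell\otimes B+A\otimes\ell'$. In the last two cases the dimension of its intersection with $\sE^\ev$ jumps only at $T$-fixed points.
\end{proof}

\begin{proposition}\label{prop:georeflexive}
The $S$-module $H^T_*(\oY_\ba)$ is reflexive.
\end{proposition}

\begin{proof}
By the Auslander--Buchsbaum formula we must show that $\pd H^T_*(\oY_\ba)_\frakp\leq\max(0,\hgt\frakp-2)$ for every prime $\frakp\subseteq S$. Join two basis vectors if the corresponding form $y_i-y_k$, $z_j-z_l$ or $y_i+z_j$ lies in $\frakp$. This divides the bases into blocks, of sizes $(\alpha_\nu,\beta_\nu)$ say, and
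$$ \hgt\frakp\geq\textstyle\sum_\nu h_\nu,\qquad h_\nu=\alpha_\nu+\beta_\nu-1. $$
Let $T'\subseteq T$ be the subtorus on which all these forms vanish. Embed $C_\ba$ into a product of Grassmannians and use their standard charts. Then all coordinates on $C_\ba\times\sE^\ev$ have weights of the three listed kinds. So a point which is not fixed by $T'$ has a non-zero coordinate whose weight is not in $\frakp$. By \ref{app:loc} we may replace $\oY_\ba$ by its $T'$-fixed locus.

At a fixed point all filtrations and the vector $v$ split according to the blocks, and each letter modifies one block. Therefore the fixed locus is a disjoint union of products of varieties of the same kind, with one factor for each block. By the K\"unneth formula and Lemma~\ref{lem:small}, the projective dimension is at most
\[ \textstyle\sum_\nu\max(0,h_\nu-2)\leq\max(0,\hgt\frakp-2).\qedhere \]
\end{proof}

\subsection{Comparison}
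We return to $(\alpha,\beta)=(n+1,n)$ and to the initial parameter $\xi^0$. The fixed points of $\oY_\ba$ are the points $(p,0)$. By \ref{app:loc} and Proposition~\ref{prop:georeflexive}, every class in $H^T_*(\oY_\ba)\otimes_S\calO$ is determined by its expansion $\sum_pf_p[(p,0)]$ with $f_p\in\calK$.

\begin{theorem}\label{thm:comparison}
In these coordinates, $H^T_*(\oY_\ba)\otimes_S\calO=\Gamma_\ba$.
\end{theorem}

\begin{proof}
Both sides are reflexive, so it suffices to compare them at a prime $\frakq$ of height one. If $\frakq$ is not critical, it contains no tangent weight of $C_\ba$. By \ref{app:loc} the localized homology then has the basis $[\sE_p]$, and \eqref{eq:Euler} gives the condition \eqref{eq:rel1}. If $\frakq$ is critical, it contains no weight of $\sE^\ev$, and the localized homology is that of the zero section $C_\ba$. By Poincar\'e duality and \eqref{eq:R}, this is described by \eqref{eq:rel2}.
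\end{proof}

\section{Multiplicities}\label{sec:main}

Now let $\xi=(\chi,\eta)$ be an arbitrary parameter, and let $Y$ be the variety \eqref{eq:Y}.

\subsection{A resolution}
We choose three parameters $\xi^0,\xi^1,\xi^2$, each obtained from $\xi$ by multiplying the characters by powers of $\iota$. We describe them for $\chi$; the second factor is treated in the same way.
\begin{itemize}
\item In each coset of $\ZZ$, the exponents of $\chi^2$ are distinct and consecutive, larger than those of $\chi$, and ordered like those of $\chi$. Ties are broken by giving the larger exponent to the smaller index.
\item The tuple $\chi^1$ has the same set of exponents as $\chi^2$, arranged to decrease with the index in each coset.
\item We put $\chi^0_i=\chi_i\iota^{m_i}$ with $m_1\gg\cdots\gg m_{n+1}\gg0$, and choose the parities so that $\chi^0$ is spherical.
\end{itemize}

Call a letter $(-,a)$ \emph{simple} if $a$ occurs exactly once among the current exponents of its factor. A simple letter sends a module $\calI(\xi')$ to another such module. We can pass from $\xi^0$ to $\xi^1$, and from $\xi^2$ to $\xi$, by words $\mathbf b$ and $\mathbf c$ of simple letters: in each coset, move the smallest exponent to its target first, then the next one, and so on.

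We pass from $\xi^1$ to $\xi^2$ by exchanging neighbouring exponents $a+1$ and $a$ along a reduced expression. Each exchange creates an inversion, so it is of the kind considered in Lemma~\ref{lem:crossing}~(1). Let $\theta_1,\ldots,\theta_\ell$ be the corresponding crossings, and put
$$ \ba=\mathbf b\,\theta_1\cdots\theta_\ell\,\mathbf c. $$
For $J\subseteq\{1,\ldots,\ell\}$, let $\ba_J$ be the word obtained by deleting the $\theta_j$ with $j\in J$. By naturality, the maps $\kappa$ make the modules $\calP_{\ba_J}$ into a commutative cube. Let $\calP_\bullet$ be its total complex, so that $\calP_i=\bigoplus_{|J|=i}\calP_{\ba_J}$.

\begin{lemma}\label{lem:resolution}
The complex $\calP_\bullet$ is a resolution of $\calI(\xi)$.
\end{lemma}

\begin{proof}
Adding a crossing replaces a complex $\mathcal Q$ by the cone of $\kappa:\mathcal Q\to\theta\mathcal Q$. If $\mathcal Q$ resolves the current principal series, then the cone resolves the next one, by exactness of $\theta$ and Lemma~\ref{lem:crossing}~(1). The simple letters are exact as well.
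\end{proof}

\subsection{The open cell}
We identify $\oY_{\ba_J}$ with the closed subvariety of $\oY_\ba$ on which the crossings $\theta_j$, $j\in J$, do not change the filtration. It is the intersection of the $\oY_{\ba_{\{j\}}}$ with $j\in J$. Let $\widetilde Y$ be the complement of $\bigcup_j\oY_{\ba_{\{j\}}}$ in $\oY_\ba$.

\begin{lemma}\label{lem:cell}
The $T$-variety $\widetilde Y$ is the product of $Y$ and a linear representation of $T$.
\end{lemma}

\begin{proof}
Simple letters involve no choice, so $C_\ba$ is a Bott--Samelson variety for a reduced expression. The open subset on which every crossing changes the filtration is the Schubert cell through the coordinate filtrations of $\xi^2$.

Let $\mathfrak u$ be the associative algebra spanned by the $E_{ki}$ with $i<k$ and $d\chi_k-d\chi_i\in\ZZ_{>0}$, and define $\mathfrak u'$ likewise. By our rule for ties, these pairs $(i,k)$ are exactly the inversions of $\chi^2$. So the group $(1+\mathfrak u)\times(1+\mathfrak u')$ acts simply transitively on the cell. The letters of $\mathbf c$ commute with this action. Putting $\sE_0=\sE(A^\chi_\bullet,B^\eta_\bullet)$, we obtain
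$$ \widetilde Y\cong\{(u,u',w)\in(1+\mathfrak u)\times(1+\mathfrak u')\times\sE_0:(u\otimes u')w\in\sE^\ev\}. $$

Call $E_{ki}\in\mathfrak u$ even if $\chi_i\chi_k^{-1}\in\iota^\ZZ$, and odd otherwise. This is an algebra grading, and by \eqref{eq:pole} the odd elements are the $E_{ki}$ with $i\to k$. Even elements preserve $\sE^\ev$ and $\sE^\odd$, and odd elements exchange them. We can write uniquely $u=g(1+t)$ and $u'=g'(1+t')$ with $g,g'$ even and $t,t'$ odd. Then
$$ u\otimes u'=(g\otimes g')(1+t\otimes t')(1+\sigma),\qquad\sigma=(1+t\otimes t')^{-1}(t\otimes1+1\otimes t'). $$
The first two factors are even and $\sigma$ is odd. Hence $(u\otimes u')w\in\sE^\ev$ if and only if $w^\odd=-\sigma w^\ev$. So $g$ and $g'$ are arbitrary, and $v=w^\ev\in\sE_0\cap\sE^\ev$ is subject only to the condition $\sigma v\in\sE_0$.

By \eqref{eq:pole}, $\sE_0\cap\sE^\ev$ is spanned by the $e_i\otimes f_j$ with $(i,j)\in\sP$, and $\sE^\odd/(\sE_0\cap\sE^\odd)$ by those with $(i,j)\in\sQ$. Writing $v$ as a matrix and transposing $t'$, we arrive at the equations \eqref{eq:Y}.
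\end{proof}

\subsection{Homology}

\begin{theorem}\label{thm:homology}
We have $\Phi(\calI(\xi))\cong\CH^T_*(Y)\otimes_S\calO$ and $\Phi(I(\xi))\cong\CH_*(Y)$. For all $i\geq0$,
$$ H_i(\frakg',K';I(\xi))\cong\bigoplus_k\gr^W_{-2k}H^{\textup{BM}}_{2k+i}(Y), $$
and no odd weights occur in $H_*^{\textup{BM}}(Y)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:crossing}~(2), the cube $\Phi(\calP_{\ba_J})$ is isomorphic to the cube of the submodules $\Gamma_{\ba_J}\subseteq\Gamma_\ba$ with their inclusions. In the coordinates given by the fixed points, push-forward along $\oY_{\ba_J}\subseteq\oY_\ba$ is also extension by zero. So Theorem~\ref{thm:comparison} gives
\begin{equation}\label{eq:cube}
 \Phi(\calP_\bullet)\cong\mathcal H_\bullet\otimes_S\calO,\qquad\mathcal H_i=\bigoplus_{|J|=i}H^T_*(\oY_{\ba_J}).
\end{equation}
The varieties $\oY_{\ba_J}$ are even. By the localization sequence for Chow groups and Lemma~\ref{lem:cell}, the cokernel of $\mathcal H_1\to\mathcal H_0$ is $\CH^T_*(\widetilde Y)\cong\CH^T_*(Y)$. Since $\Phi$ is right exact, Lemma~\ref{lem:resolution} gives the first isomorphism. The second one follows by reduction modulo $\frakm$, see \ref{app:even}.

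By \eqref{eq:P} and Proposition~\ref{prop:reflexive}, the terms of $\calP_\bullet$ have no higher homology. Hence $\Phi(\calP_\bullet)$ is quasi-isomorphic to the standard complex computing $H_*(\frakg',K';\calI(\xi))$. The latter consists of free $\calO$-modules, and its reduction modulo $\frakm$ is the standard complex of $I(\xi)$. By \eqref{eq:cube},
$$ H_i(\frakg',K';I(\xi))\cong H_i(\mathcal H_\bullet\otimes_S\mathrm{Kos}_\bullet), $$
where $\mathrm{Kos}_\bullet$ is the Koszul complex of the sequence $(y,z)$.

Now apply \ref{app:MV} to $\oY_\ba\times(A\oplus B)$. As closed subvarieties take the $\oY_{\ba_{\{j\}}}\times(A\oplus B)$ and the products of $\oY_\ba$ with the coordinate hyperplanes. All intersections are even by Lemma~\ref{lem:strata}, and their complex is $\mathcal H_\bullet\otimes_S\mathrm{Kos}_\bullet$. The complement is $\widetilde Y\times T$. Its equivariant homology is $H_*^{\textup{BM}}(Y)$, up to an even shift with the corresponding Tate twist. This proves the remaining assertions.
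\end{proof}

\subsection{Continuity}
In rank one the following statement was proved in \cite{FO}; see \cite{AC} for recent work on automatic continuity. We claim no novelty for it, and include the short proof available here.

\begin{proposition}\label{prop:continuity}
Every $(\frakg',K')$-invariant functional on $I(\xi)$ extends continuously to $\pi_\chi\widehat\otimes\tau_\eta$.
\end{proposition}

\begin{proof}
Pull the functional back along the surjection $I(\xi^0)\otimes F\to I(\xi)$ provided by Lemma~\ref{lem:resolution}. By Theorem~\ref{thm:relations} it has the form $\Lambda\circ\zeta$, where $\Lambda$ is a linear form on $\Gamma/\frakm\Gamma$ and $\Gamma=\zeta(\calI(\xi^0)\otimes F)$.

Choose $0\neq q\in\calO$ such that $q\zeta$ is a holomorphic family of continuous functionals near $0$. Then $q\Gamma\subseteq\calO^{\dim F}$. By the Artin--Rees lemma, $\Lambda\circ\zeta$ is a finite linear combination of Taylor coefficients of the $q\zeta_p$, so it is continuous. By the Casselman--Wallach theorem~\cite{Wal92} the surjection extends to an open map of the smooth globalizations, whose kernel is the closure of the algebraic kernel. Hence the functional descends continuously.
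\end{proof}

Continuous invariant functionals on $\pi_\chi\widehat\otimes\tau_\eta$ are the same as continuous $G'$-intertwining operators $\pi_\chi\to\tau_{\eta^{-1}}$; compare \cite[Section~3.4]{FO}. Together with \eqref{eq:ExtHom}, Theorem~\ref{thm:homology} and the duality between $H_c^*$ and $H_*^{\textup{BM}}$, this proves Theorem~\ref{thm:A}.

\subsection{The holomorphic family}

\begin{theorem}\label{thm:ideal}
Under the isomorphism of Theorem~\ref{thm:homology}, the map $Z^\circ:\Phi(\calI(\xi))\to\calO$ agrees, up to a unit, with the push-forward $\CH^T_*(Y)\otimes_S\calO\to\CH^T_*(\AA)\otimes_S\calO=\calO$. The image $\calJ$ is contained in no prime of height one.
\end{theorem}

\begin{proof}
The only $T$-fixed point of $Y$ is $0$, so $\Phi(\calI(\xi))$ has rank one. The two maps are therefore proportional over $\calK$. It suffices to show that neither image lies in a prime of height one.

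By (W4), the zero set of $Z^\circ$ is contained in the critical hyperplanes. Each of these contains points in the region of convergence at which $L(\xi(y,z))$ is finite, and there $Z^\circ\neq0$ by Lemma~\ref{lem:nonzero}. So the zero set has codimension at least two.

On the other hand, $Y$ contains the linear subspaces $\{v=0\}$ and $\{t=t'=0\}$. Their multidegrees are the product of the weights of the $v_{ij}$ and the product of the weights of the $t_{ki}$ and $t'_{jl}$. These are coprime.
\end{proof}

The module $\CH^T_*(Y)$ is generated by the classes of $T$-stable subvarieties, so Theorem~\ref{thm:ideal} gives the description of $\calJ$ in Theorem~\ref{thm:C}. Reducing modulo $\frakm$ gives the surjection $\Phi(I(\xi))\cong\CH_*(Y)\to\calJ/\frakm\calJ$. By the Artin--Rees lemma, every linear form on $\calJ/\frakm\calJ$ is given by a differential operator with constant coefficients evaluated at $0$. This proves Theorem~\ref{thm:C}.

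\begin{corollary}\label{cor:one}
Each of the conditions (1)--(4) in Theorem~\ref{thm:B} is equivalent to $Y=\AA$. If $Y\neq\AA$, the multiplicity is at least two.
\end{corollary}

\begin{proof}
The equation in \eqref{eq:Y} indexed by $(k,l)\in\sQ$ is a sum of terms $\pm(t^p)_{ki}v_{ij}(t'^q)_{jl}$ with $(i,j)\in\sP$ and $|p-q|=1$. Its monomials correspond bijectively to the zigzags ending at $(k,l)$, so there is no cancellation. Hence (4) is equivalent to $Y=\AA$.

If $Y=\AA$, then (1) and (3) follow from Theorem~\ref{thm:A}, and (2) holds because $\calJ=\calO$. Suppose that $Y\neq\AA$. Then all multidegrees have positive degree, so $\calJ\subseteq\frakm$ and (2) fails. Since $\calJ$ lies in no prime of height one, it is not principal. So the multiplicity is at least $\dim\calJ/\frakm\calJ\geq2$. Finally, by Theorem~\ref{thm:homology} the sum $\sum_i(-1)^i\dim\Ext^i$ is the compactly supported Euler characteristic of $Y$. This equals the number of $T$-fixed points, which is one. Therefore (3) fails too.
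\end{proof}

\appendix

\section{Equivariant homology}\label{app}

We recall the facts used above; see \cite{EG98,Bri97}. For a $T$-variety $X$, the equivariant Chow group $\CH^T_*(X)$ and the equivariant Borel--Moore homology $H^T_*(X)$ are finitely generated graded modules over $S=H^*_T(\mathrm{pt})$ for all varieties considered in this paper.

\subsection{Even varieties}\label{app:even}
The module $\CH^T_*(X)$ is generated by the classes of $T$-stable subvarieties, and $\CH^T_*(X)\otimes_S\CC=\CH_*(X)$. We call $X$ \emph{even} if the cycle map $\CH^T_*(X)\to H^T_*(X)$ is bijective. Then the odd homology vanishes, and $H^T_{2k}(X)$ is pure of weight $-2k$.

If $X$ has a filtration by closed $T$-stable subvarieties with even strata, then the localization sequences show that $X$ is even, and that $H^T_*(X)$ has a filtration by the homologies of the strata. Equivariant vector bundles and projective bundles over an even variety are even, and their homology is a direct sum of shifts of that of the base. The same holds for $\PP(W_1)\setminus\PP(W_2)$, where $W_2\subsetneq W_1$ are equivariant vector bundles, since this is a vector bundle over $\PP(W_1/W_2)$.

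\subsection{Localization}\label{app:loc}
Let $X_0\subseteq X$ be closed and $T$-stable, and let $\frakp\subseteq S$ be a prime. Suppose that the stabilizer of each point of $X\setminus X_0$ lies in the kernel of a character of $T$ whose differential is not in $\frakp$. Then $H^T_*(X_0)_\frakp\to H^T_*(X)_\frakp$ is an isomorphism. The same holds for Chow groups.

\subsection{The weight spectral sequence}\label{app:MV}
Let $X_1,\ldots,X_\ell\subseteq X$ be closed and $T$-stable, with complement $X^\circ$, and put $X_J=\bigcap_{j\in J}X_j$ and $X_\emptyset=X$. There is a Mayer--Vietoris spectral sequence of mixed Hodge structures
$$ E^1_{i,q}=\bigoplus_{|J|=i}H^T_q(X_J)\ \Longrightarrow\ H^T_{q+i}(X^\circ), $$
whose first differential is the alternating sum of the push-forward maps. If all $X_J$ are even, the higher differentials vanish because they would change the weight. Then $H^T_*(X^\circ)$ has only even weights, and $E^2_{i,2k}=\gr^W_{-2k}H^T_{2k+i}(X^\circ)$.

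\end{document}
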